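\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Th}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Co}{Corollary}
\newtheorem{Lm}{Lemma}
\newtheorem{Dfi}{Definition}
\newtheorem{Rm}{Remark}
\numberwithin{equation}{section}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\ep}{\varepsilon}
\newcommand{\p}{\partial}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Cr}{cr}

\begin{document}
\title{Knotted Surfaces of Bounded Willmore Energy.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract :} {\it We prove that a closed surface of genus $g$ embedded in $\R^3$ with Willmore energy $W$ is isotopic to a polyhedron with at most $C\,W(W+g)^2$ triangles. Hence only finitely many isotopy classes occur under a bound on the genus and on the energy. For knotted tori, the known lower bound for the energy involved only the bridge number. We show that the least energy of a knot type lies between two powers of its crossing number, and that it bounds the hyperbolic volume linearly. The last estimate is optimal up to the constant.}

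\medskip

\noindent{\bf Math. Class.} 53A05, 53C42, 49Q10, 57K10, 57K32.

\section{Introduction}

In this paper a {\it surface} is a smooth, closed, connected surface $\Sigma$ embedded in $\R^3\subset\Sp^3=\R^3\cup\{\infty\}$. Two surfaces, smooth or polyhedral, are {\it isotopic} if an orientation preserving homeomorphism of $\Sp^3$ carries one to the other. We write $g$ for the genus of $\Sigma$, $\nu$ for a unit normal, $\II$ for the second fundamental form and $\kappa_1,\kappa_2$ for the principal curvatures. The letters $C$ and $c$ stand for positive universal constants. The {\it Willmore energy}
\[
W=W(\Sigma):=\frac14\int_\Sigma(\kappa_1+\kappa_2)^2\,dA
\]
is invariant under M\"obius transformations.

For a knot type $K$, let $W(K)$ be the infimum of $W$ over the tori which bound in $\Sp^3$ a solid torus with core $K$. For the unknot it equals $2\pi^2$, by the theorem of Marques and Neves \cite{MN}. The study of the other knot types was started by Langevin and Rosenberg, who obtained $W(K)\ge8\pi$, and was continued by Kuiper and Meeks.

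\begin{Th}\cite{LR,KM}
\label{th-bridge}
If $K$ has bridge number $b(K)$, then $W(K)\ge4\pi\,b(K)$.\hfill$\Box$
\end{Th}

This comes from the inequality $W\ge\frac12\int|\kappa_1\kappa_2|\,dA$, which holds for tori. Nothing more can be obtained in that way, since thin tubes make the right-hand side as close to $4\pi b(K)$ as one wishes. There are infinitely many two-bridge knots, so Theorem~\ref{th-bridge} leaves the following question open.

\medskip

{\it Can infinitely many isotopy classes of surfaces of a given genus be realized below a fixed level of the Willmore energy?}

\medskip

For curves, Freedman, He and Wang \cite{FHW} proved that the M\"obius energy bounds the crossing number. For surfaces, finiteness of the number of isotopy classes is known for non-local energies above the scale invariant exponent \cite{KSM}. For immersions there is the compactness theorem of Langer \cite{Lan}, extended by Breuning \cite{Br}, under bounds on the area and on $\|\II\|_{L^p}$ with $p>2$. These results use self-repulsion, or graph representations at a uniform scale. The Willmore energy provides neither: sheets can come arbitrarily close to each other, and curvature can concentrate at widely separated scales.

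Such concentration is described by the bubble trees of Mondino and Rivi\`ere \cite{MR} and of Chen and Li \cite{ChL}; see also \cite{SSW} for the level $8\pi$. It is shown in \cite{MR} that, under a bound on the area and on $\int|\II|^2$, the bubble tree of a sequence of immersed spheres retains their homotopy class. Regular homotopy classes in the sublevel sets of $W$ are studied in \cite{MS}. Homotopies let sheets cross, so they do not see knotting. As far as we know, the question above had not been answered, even for tori.

Our main result gives a quantitative negative answer.

\begin{Th}
\label{th-main}
Every surface of genus $g$ and Willmore energy $W$ is isotopic to an embedded polyhedral surface with at most $C\,W(W+g)^2$ triangles.\hfill$\Box$
\end{Th}

\begin{Co}
\label{co-count}
For $\Lambda\ge4\pi$, the surfaces with $W+g\le\Lambda$ fall into at most $\exp(C\Lambda^3\log\Lambda)$ isotopy classes.\hfill$\Box$
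\end{Co}

An isotopy class in $\Sp^3$ splits into at most two isotopy classes in $\R^3$, so the corollary holds for those as well. For tori we obtain two lower bounds which are not controlled by the bridge number. We write $\Cr(K)$ for the crossing number.

\begin{Th}
\label{th-cr}
For every non-trivial knot $K$,
\[
c\,\Cr(K)^{1/6}\le W(K)\le20\pi\,\Cr(K)\quad.
\]
\hfill$\Box$
\end{Th}

\begin{Th}
\label{th-vol}
For every hyperbolic knot $K$,
\[
\Vol(\Sp^3\setminus K)\le C\,W(K)\quad.
\]
\hfill$\Box$
\end{Th}

\begin{Rm}
The order in Theorem~\ref{th-vol} is optimal. By Lackenby \cite{La1}, a hyperbolic knot with a prime, twist-reduced, alternating diagram having $t$ twist regions has volume at least $c\,(t-2)$. The two-bridge knot $K_n$ with Conway notation $[2,\dots,2]$, with $2n$ entries, has $2n$ twist regions and $4n$ crossings. Hence $c\,n\le W(K_n)\le80\pi n$, whereas Theorem~\ref{th-bridge} gives $8\pi$. We do not claim that the exponents in Theorems~\ref{th-main} and~\ref{th-cr} are optimal.\hfill$\Box$
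\end{Rm}

\begin{Rm}
Finiteness fails in codimension two. Place the $(2,2n+1)$ torus knot $C^2$-close to a doubly covered circle in an open half-space of $\R^3$, and spin it in $\R^4$ about the boundary plane. The resulting tori have bounded Willmore energy. Their complements have the groups of these knots, which are pairwise distinct.\hfill$\Box$
\end{Rm}

We follow the scheme of \cite{MR}: extract a good gauge, cut and fill the necks, and decompose the domain into finitely many pieces, each of which is rescaled separately. In \cite{MR} these operations are performed on the source of the immersion. We perform them on the ambient space, so that they preserve embeddedness. The gauge becomes a foliation of $\R^3$ by round spheres, and each neck is replaced by a short one through a homeomorphism of $\R^3$.

We borrow several other ideas. Counting critical points with the area formula goes back to Chern and Lashof \cite{CL}. Lemma~\ref{lm-flat} is a variant, without area assumption, of Simon's decomposition lemma \cite{Si}, and it uses Ilmanen's local Gauss--Bonnet argument \cite{Il}. Section~5 is in the spirit of the normal surface theory of Kneser and Haken. Section~6 uses Thurston's straightening \cite{Th}. From three-dimensional topology we use Alexander's theorem, that a tame sphere in $\Sp^3$ bounds a ball on each side, and its standard consequences for discs \cite{Ha}.

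\medskip

Here is the plan. Section~2 constructs the gauge and Section~3 treats a single neck. In Section~4 we shorten all the necks at once, and in Section~5 we deduce Theorem~\ref{th-main}. Section~6 proves Theorem~\ref{th-vol}. The last section contains the proofs of Corollary~\ref{co-count} and Theorem~\ref{th-cr}.

\section{A good gauge among the foliations by round spheres.}

A surface of genus zero is isotopic to the boundary of a tetrahedron, so from now on $g\ge1$. Let $d\mu:=|\II|^2dA$, viewed as a measure on $\R^3$. By the Gauss--Bonnet formula its mass is
\[
E:=\mu(\R^3)=4W+8\pi(g-1)\ge4W\ge16\pi\quad.
\]
Given $a\in\R^3$, put
\[
u(x):=(x-a)\cdot\nu(x)\quad,\qquad d\sigma_a:=d\mu+\frac{u^2}{|x-a|^4}\,dA\quad.
\]
Simon's monotonicity formula \cite[Section 1]{Si} bounds the integral of $u^2/|x-a|^4$ and the area ratios by $CW$. Thus, for all $a$ and $r$,
\be
\label{mono}
\Area(\Sigma\cap B_r(a))\le CWr^2\quad,\qquad\sigma_a(\R^3)\le CE\quad.
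\ee

Let $|\xi|\le1/2$. Every $x\ne a$ can be written in a unique way as
\[
x=a+t\,(\xi+\theta)\quad,\qquad t>0\ ,\ \theta\in\Sp^2\quad.
\]
We set $f(x)=f_{a,\xi}(x):=t$ and call $\xi$ the {\it gauge}. The {\it leaf} $L_t:=\{f=t\}$ is the round sphere with centre $a+t\xi$ and radius $t$, and $\theta$ is its outer normal. We have
\be
\label{compare}
\tfrac23|x-a|\le f(x)\le2|x-a|\quad,\qquad\nabla f=\frac{\theta}{1+\theta\cdot\xi}\quad.
\ee

Suppose that $L_t$ is transverse to $\Sigma$. Put $v:=\theta\cdot\nu$ and $\om:=\sqrt{1-v^2}$. Let $k_n$ be the normal curvature of the curve $\Sigma\cap L_t$ in $\Sigma$, let $k_g$ be its geodesic curvature as the boundary of $\Sigma\cap\{f\le t\}$, and let $\kappa$ be its geodesic curvature in $L_t$. Taking the components of its curvature vector along $\theta$ and $\nu$ gives the last two of the identities
\be
\label{slice}
|\nabla^\Sigma f|=\frac{\om}{1+\theta\cdot\xi}\quad,\qquad\om\,k_g=\frac1t+v\,k_n\quad,\qquad\om\,|\kappa|=\Big|k_n+\frac vt\Big|\quad.
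\ee

\begin{Lm}{\bf[Choice of the gauge]}
\label{lm-gauge}
Let $0<\beta\le1/2$ and let $U\subset\Sigma\setminus\{a\}$ be a Borel set.
\begin{itemize}
\item[i)] If $\mu(U)\le c\beta^3$, there is $|\xi|<\beta$ such that all the critical points of $f_{a,\xi}|_\Sigma$ in $U$ are non-degenerate local minima.
\item[ii)] If $\sigma_a(U)\le c\beta^3$, there is $|\xi|<\beta$ such that $f_{a,\xi}|_\Sigma$ has no critical point in $U$.\hfill$\Box$
\end{itemize}
\end{Lm}

\noindent{\bf Proof of Lemma~\ref{lm-gauge}.} A point $x$ is critical when the centre of its leaf lies on its normal line. This means that, for some $s$ with $|s|=f(x)$,
\[
\xi=\Xi(x,s):=\frac{x-a+s\,\nu(x)}{|s|}\quad.
\]
The Hessian of $f|_\Sigma$ at $x$ is then a positive multiple of that of the squared distance to the centre. Its eigenvalues are therefore positive multiples of $1-s\kappa_1$ and $1-s\kappa_2$. The Jacobian of $\Xi$ is
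\[
J=|1-s\kappa_1|\,|1-s\kappa_2|\ \frac{|u|}{s^4}\quad.
\]
By (\ref{compare}) only the values $\frac23|x-a|\le|s|\le2|x-a|$ occur, and over this range
\[
\int J\,ds\le C\,\big(|x-a|^{-2}+|\II|^2\big)\quad.
\]
At a critical point which is not a non-degenerate minimum we have $|s|\,|\II|\ge1$, so that $|x-a|^{-2}\le4|\II|^2$. At any critical point we have $|u|\ge|s|(1-|\xi|)\ge|x-a|/3$, so that $|x-a|^{-2}\le9u^2/|x-a|^4$. By the area formula, the gauges which fail in i) form a set of measure at most $C\mu(U)$, and those which fail in ii) a set of measure at most $C\sigma_a(U)$. For $c$ small these sets cannot cover $B_\beta(0)$.\hfill$\Box$

\medskip

In the next lemma it is important that $\ep(\eta)$ does not depend on the number of sheets.

\begin{Lm}{\bf[Flat sheets]}
\label{lm-flat}
For every $0<\eta<1/10$ there is $\ep(\eta)\in(0,1)$ with the following property. If $\mu(B_{6r}(a))\le\ep(\eta)$, there is a closed round ball $B$, with boundary transverse to $\Sigma$, such that $B_r(a)\subset B\subset B_{2r}(a)$ and
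\begin{itemize}
\item[i)] every component of $\Sigma\cap B$ is a disc;
\item[ii)] for every component $D$ which meets $B_{r/10}(a)$ there is a plane $\Pi$ such that $D$ lies in the slab $\{\dist(\cdot,\Pi)\le\eta r\}$ and separates, in $B$, the two sides of this slab.\hfill$\Box$
\end{itemize}
\end{Lm}

\noindent{\bf Proof of Lemma~\ref{lm-flat}.} Let $r=1$ and $\ep=\ep(\eta)$. All the inclusions below leave some room, so we may move $a$ slightly and assume $a\notin\Sigma$. By Lemma~\ref{lm-gauge} i) there is $|\xi|<1/10$ such that $f|_\Sigma$ has only non-degenerate minima as critical points in $\{f\le4\}$. By Morse theory, for each regular value $t\le4$ the components of $\Sigma\cap\{f\le t\}$ are discs, and each contains exactly one critical point. Take $B:=\{f\le t_0\}$ for a regular value $t_0$ close to $3/2$. This gives i).

Let $D$ be as in ii). Denote by $D_t$ the component of $\Sigma\cap\{f\le t\}$ with the same minimum as $D$. The Gauss--Bonnet formula gives $\int_{\p D_t}k_g\le2\pi+\ep$. We integrate in $t$ up to a regular value $t_1\in(3,4)$. By (\ref{slice}) and the coarea formula,
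\[
\int_{D_{t_1}}\frac{f^{-1}+v\,k_n}{1+\theta\cdot\xi}\ dA\le C\quad.
\]
Hence $\Area(D_{t_1})\le C+C\sqrt{\ep\,\Area(D_{t_1})}$, and so $\Area(D_{t_1})\le C$.

We can therefore choose a regular value $t\in(2,3)$ such that the connected curve $\p D_t$ has length at most $C$ and satisfies $\int_{\p D_t}|\II|^2\le C\ep$. Along this curve $\nu$ stays within $C\sqrt\ep$ of a fixed unit vector $e$. The curve thus stays within $C\sqrt\ep$ of a plane $\Pi$ orthogonal to $e$.

Suppose that a point of $D_t$ is at distance $h+C\sqrt\ep$ from $\Pi$. Then every linear function whose direction is within $ch$ of $e$ has an interior extremum on $D_t$. This forces $ch^2\le\int_{D_t}|\kappa_1\kappa_2|\le\ep$. So for $\ep$ small, $D_t$ lies in the slab of ii).

Since $D$ meets $B_{1/10}(a)$, the plane $\Pi$ passes within $t/4$ of the centre of $L_t$. The curve $\p D_t$ therefore stays far from the poles $\theta=\pm e$ of $L_t$, and its tangent is almost orthogonal to $e$. Its longitude is strictly monotone, so it separates the poles. Hence $D_t$ separates the two sides of the slab in $\{f\le t\}$, and $D=D_t\cap B$ separates them in $B$.\hfill$\Box$

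\section{Cutting and filling a neck.}

Let $P(\phi,w)\in\Sp^2$ be the point with longitude $\phi$ and latitude $w$.

\begin{Dfi}
\label{df-neck}
A {\it standard neck of radius $T$} is a finite union of disjoint smooth annuli
\[
\Big\{a+t\big(\xi+{\mathcal R}(t)\,P(\phi,w_l(t,\phi))\big)\ :\ T/2\le t\le T\ ,\ \phi\in\R/2\pi\mathbb Z\Big\}\quad,
\]
where $|\xi|\le1/2$, ${\mathcal R}(t)\in SO(3)$, $|{\mathcal R}'|\le C/T$ and $|w_l|+|\p_\phi w_l|\le1/2$.\hfill$\Box$
\end{Dfi}

The longitudes $\phi$ of two points $x,y$ of a standard neck differ by at most $C|x-y|/T$.

\begin{Lm}{\bf[Cutting and filling]}
\label{lm-neck}
There is a universal $\ep_1>0$ with the following property. Assume that $R\ge128\,r$ and $\sigma_a(B_R(a)\setminus B_r(a))\le\ep_1$. Then there are a gauge $\xi$, radii $t_-\in[4r,8r]$ and $t_+\in[R/8,R/4]$, and a homeomorphism $\Psi$ of $\R^3$ such that
\begin{itemize}
\item[i)] $\Psi$ is the identity on $\{f\ge t_+\}$, and it is the homothety with centre $a$ and ratio $t_+/(2t_-)$ on $\{f\le t_-\}$;
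\item[ii)] $\Psi(\Sigma)$ is smooth, and its part in $\{t_+/2\le f\le t_+\}$ is a standard neck of radius $t_+$ and of area at most $CWt_+^2$.\hfill$\Box$
\end{itemize}
\end{Lm}

\noindent{\bf Proof of Lemma~\ref{lm-neck}.} Let $\beta<1/4$ be a small universal constant and let $\ep_1:=c\beta^3$. By Lemma~\ref{lm-gauge} ii) there is $|\xi|<\beta$ such that all the leaves $L_t$ with $4r\le t\le R/4$ are transverse to $\Sigma$. The curves
\[
\Gamma_t:=\{\theta\in\Sp^2\ :\ a+t(\xi+\theta)\in\Sigma\}
\]
then move by a smooth isotopy of $\Sp^2$.

\medskip

STEP 1: {\it two good leaves.} By (\ref{mono}), (\ref{slice}) and the coarea formula, each of the intervals $[4r,8r]$ and $[R/8,R/4]$ contains a value $t$ such that, after rescaling to $t=1$,
\be
\label{good}
\int_{\Gamma_t}\frac{|\II|^2+u^2}{\om}\,ds\le C\beta^3\quad,\qquad\mbox{length}(\Gamma_t)\le CW\quad.
\ee
We call these values $t_-$ and $t_+$. On such a leaf $|v|\le|u|+\beta$. Distinguishing whether $|v|\le1/2$ or not, we get $\om^{-1}\le2+16\,u^2\om^{-1}$. By (\ref{slice}) and (\ref{good}), every arc $I\subset\Gamma_t$ satisfies
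\[
\int_I|\kappa|\le\int_I\frac{|\II|+|u|+\beta}{\om}\le\int_I\frac{3\beta}{\om}+\frac1\beta\int_I\frac{|\II|^2+u^2}{\om}\le6\beta\,|I|+C\beta^2\quad.
\]
A closed space curve has total curvature at least $2\pi$. So each component of $\Gamma_t$ has length at least $6$, and the number $k$ of components is at most $CW$.

Parametrize the components periodically by arclength. On each parameter interval of length $20$ we have $\int|\kappa|\le C\beta$, so the corresponding arc is $C\beta$-close in $C^1$ to a great circle. If two of these great circles made an angle larger than $C'\beta$, with $C'$ large, the two arcs would cross transversally. This is impossible because $\Gamma_t$ is embedded. Hence all the arcs are $C\beta$-close in $C^1$ to the same equator.

The longitude is then a covering map on each component, and it has degree one since the component is embedded. For $\beta$ small we conclude that, for suitable ${\mathcal R}_\pm\in SO(3)$, the curve $\Gamma_{t_\pm}$ is the union of the $k$ graphs ${\mathcal R}_\pm P(\phi,w_l^\pm(\phi))$, with
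\[
w_1^\pm<\dots<w_k^\pm\quad,\qquad|w_l^\pm|+|\p_\phi w_l^\pm|\le1/4\quad.
\]

\medskip

STEP 2: {\it the filling.} Write $\Gamma_t=h_t(\Gamma_{t_+})$, where $h_t$ is an isotopy of $\Sp^2$ with $h_{t_+}=id$. We may assume $k\ge1$, since otherwise $\Psi$ can be taken of the form $(t,\theta)\mapsto(\tau(t),\theta)$. Each of $\Gamma_{t_\pm}$ cuts $\Sp^2$ into a chain made of a southern disc, $k-1$ annuli and a northern disc. Composing ${\mathcal R}_-$ with a half turn if necessary, we may assume that $h_{t_-}$ takes the southern disc to the southern disc.

On $[t_+/2,t_+]$, let ${\mathcal R}(t)$ go from ${\mathcal R}_-$ to ${\mathcal R}_+$ and let $\chi(t)$ go from $0$ to $1$. We take both constant near the ends and with speed at most $C/t_+$. Set $w_l:=\chi w_l^++(1-\chi)w_l^-$. These functions remain ordered, so they define a standard neck, of area at most $Ck\,t_+^2$.

The curves $\Gamma_t$ are still graphs for $t$ close to $t_\pm$. We let $w_l^\pm$ follow these graphs on arbitrarily short intervals at the two ends, which changes the area as little as we wish. The neck then joins smoothly with $\Sigma\cap\{f\ge t_+\}$ and with the dilated copy of $\Sigma\cap\{f\le t_-\}$.

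\medskip

STEP 3: {\it the homeomorphism.} The slices of the standard neck can be written as $h'_t(\Gamma_{t_+})$, where $h'_t$, $t_+/2\le t\le t_+$, is an isotopy with $h'_{t_+}=id$. The map $q:=(h'_{t_+/2})^{-1}\circ h_{t_-}$ preserves the orientation, each circle of $\Gamma_{t_+}$ and each complementary region.

We claim that $q$ is isotopic to the identity through homeomorphisms preserving $\Gamma_{t_+}$. We may first arrange that $q$ fixes the circles pointwise. Up to isotopy it is then the identity on the two discs and a power of the Dehn twist on each annulus. A full rotation of one circle transfers a twist from the region below it to the region above it. Working from south to north we move all the twists into the northern disc, where they are trivial. This proves the claim.

Let $q_t$ be such an isotopy, with $q_{t_+}=id$ and $q_{t_-}=q$. Let $\tau$ be the increasing affine bijection from $[t_-,t_+]$ to $[t_+/2,t_+]$. In the coordinates $(t,\theta)$ put
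\[
\Psi(t,\theta):=\big(\tau(t)\,,\ h'_{\tau(t)}\circ q_t\circ h_t^{-1}(\theta)\big)\quad.
\]
This map takes $\Sigma\cap\{t_-\le f\le t_+\}$ to the standard neck. It leaves $\theta$ unchanged for $t=t_\pm$, so it extends as required in i).\hfill$\Box$

\section{Domain decomposition and the essential radius.}

The following function measures the scale below which $\Sigma$ has no topology.

\begin{Dfi}
The {\it essential radius} $\rho_\Sigma(x)$ at $x\in\R^3$ is the supremum of the radii $r$ such that every loop in $\Sigma\cap B_r(x)$ is null-homotopic in $\Sigma$.\hfill$\Box$
\end{Dfi}

It is positive and $1$-Lipschitz, and it is finite because $g\ge1$. The integral of $\rho_\Sigma^{-2}$ over $\Sigma$ is scale invariant. It is not bounded in terms of $E$, because of long necks. The aim of this section is to remove that obstruction.

\begin{Prop}{\bf[Domain decomposition]}
\label{pr-short}
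The surface $\Sigma$ is isotopic to a surface $\Sigma'$ such that
\[
\int_{\Sigma'}\rho_{\Sigma'}^{-2}\ dA\le C\,W E^2\quad.
\]
\hfill$\Box$
\end{Prop}

We first locate the points where the curvature concentrates.

\begin{Lm}{\bf[Concentration points]}
\label{lm-points}
Let $0<\ep<1$. There are disjoint balls $B_{r_i}(a_i)$, $1\le i\le N$, with $N\le E/\ep$, having the following properties. Here $R_1:=\infty$ and $R_i:=\min_{j<i}|a_i-a_j|$.
\begin{itemize}
\item[i)] If $\mu(B_r(x))>\ep$, then $|x-a_i|+r_i<5r$ for some $i$.
\item[ii)] For every $s>0$, each $a_j$ is within distance $s$ of some $a_i$ with $R_i\ge s$.\hfill$\Box$
\end{itemize}
\end{Lm}

\noindent{\bf Proof of Lemma~\ref{lm-points}.} Call a ball {\it heavy} if its $\mu$-measure exceeds $\ep$. The radii of heavy balls are bounded below, since $\Sigma$ is smooth. Choose heavy balls one after another. Each is disjoint from the previous ones, and its radius is at most twice the infimum of the radii still available. The process stops after at most $E/\ep$ steps. A heavy ball $B_r(x)$ meets one of the chosen balls, and the first one it meets has $r_i\le2r$. This gives i).

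Now reorder the centres as in the farthest-first traversal of \cite{Go}: $a_i$ is, among the remaining centres, one which is farthest from $\{a_1,\dots,a_{i-1}\}$. Then $R_i$ is non-increasing. If $m$ is the last index with $R_m\ge s$, every centre is within distance $s$ of $\{a_1,\dots,a_m\}$. This gives ii).\hfill$\Box$

\medskip

\noindent{\bf Proof of Proposition~\ref{pr-short}.} Apply Lemma~\ref{lm-points} with $\ep=\ep(1/20)$ from Lemma~\ref{lm-flat}, and consider the $1$-Lipschitz function
\[
d(x):=\min_i\ \big(|x-a_i|+r_i\big)\quad.
\]
The ball $B_{d(x)/5}(x)$ is not heavy. Lemma~\ref{lm-flat} i) therefore gives
\be
\label{rho-d}
\rho_\Sigma\ge d/30\quad\mbox{ on }\R^3\quad.
\ee
We replace $R_1$ by a finite number larger than $r_1$, than $\max_\Sigma d$ and than all the other $R_i$. Lemma~\ref{lm-points} ii) remains true for $s\le R_1$. Note that $r_i\le R_i$ for all $i$.

\medskip

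STEP 1: {\it the necks.} For each $i$ we {\it mark} the following radii: $r_i$, $R_i$, the distances $|a_i-a_j|$ for $j\ne i$, and enough further radii to ensure that every open shell around $a_i$ between consecutive marked radii has $\sigma_{a_i}$-measure at most $\ep_1$. By (\ref{mono}), at most $CE$ radii are marked for each $i$. So there are at most $CE^2$ marked radii in all.

Let $m<m'$ be consecutive marked radii in $[r_i,R_i]$ with $m'\ge2^{11}m$. We apply Lemma~\ref{lm-neck} with $a=a_i$, $r=4m$ and $R=m'/4$. We call ${\mathcal N}:=\{t_-\le f\le t_+\}$ a {\it neck}, with {\it inner ball} $\{f<t_-\}$ and {\it outer ball} $\{f\le t_+\}$. By (\ref{compare}),
\be
\label{where}
\{48m\le|x-a_i|\le m'/64\}\subset{\mathcal N}\subset\{8m\le|x-a_i|\le m'/8\}\quad.
\ee
None of the distances $|a_i-a_j|$ lies in $(m,m')$. Hence $\frac78|x-a_i|\le d(x)\le2|x-a_i|$ on ${\mathcal N}$, and
\be
\label{d-f}
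\tfrac7{16}f\le d\le3f\quad\mbox{ on }{\mathcal N}\quad.
\ee

We claim that, for any two necks, either the outer balls are disjoint, or the outer ball of one lies in the inner ball of the other. For necks with the same centre this follows from (\ref{where}). Let now $i<j$ and $m^*:=|a_i-a_j|$, so that $m^*\ge R_j$. An outer ball with centre $a_j$ lies in $\{\frac78m^*\le|x-a_i|\le\frac98m^*\}$. Since $m^*$ is marked for $i$, this shell misses all the necks with centre $a_i$. The claim follows.

Let $\Phi$ be the composition of the homeomorphisms $\Psi$ of all the necks, applied in order of increasing outer radius. Put $\Sigma':=\Phi(\Sigma)$. We call {\it bodies} the closures of the components of the complement of the necks. By the claim, $\Phi$ is a homothety on each body, and on each neck it is the corresponding $\Psi$ followed by a homothety. So $\Sigma'$ is a smooth surface isotopic to $\Sigma$. It is made of dilated copies of the parts of $\Sigma$ in the bodies and of at most $CE^2$ standard necks.

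\medskip

STEP 2: {\it the essential radius of $\Sigma'$.} Let ${\mathcal B}$ be a body on which $\Phi$ has ratio $\lambda$. We show that
\be
\label{rho-body}
\rho_{\Sigma'}(\Phi(x))\ge c\,\lambda\,d(x)\quad\mbox{ for }x\in{\mathcal B}\quad.
\ee
Composing with a homothety, we may assume that $\Phi$ is the identity on ${\mathcal B}$. Let $B:=B_{c_1d(x)}(x)$, where $c_1$ is a small constant.

If $B$ meets a boundary sphere of ${\mathcal B}$, then by (\ref{d-f}) the radius of this sphere is comparable to $d(x)$. So is the thickness of the shell behind it, which carries a standard neck. Hence $B$ lies in the union of ${\mathcal B}$ and of these shells. Moreover, the longitude varies by at most $Cc_1$ on the part of each standard neck inside $B$.

Take a loop in $\Sigma'\cap B$. If it misses ${\mathcal B}$, it lies in one annulus of a standard neck and does not wind around it, so it is null-homotopic. Otherwise we slide its parts in the standard necks, along the lines $\phi=const$, onto the boundary circles which lie in ${\mathcal B}$. This produces a homotopic loop in $\Sigma\cap{\mathcal B}\cap B_{Cc_1d(x)}(x)$. For $c_1$ small, this loop is null-homotopic in $\Sigma$ by (\ref{rho-d}). Applying $\Phi$, we see that it is null-homotopic in $\Sigma'$. This proves (\ref{rho-body}).

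On a standard neck of radius $T$ we have $\rho_{\Sigma'}\ge cT$. Near its boundary spheres this follows from (\ref{rho-body}), (\ref{d-f}) and the Lipschitz property. Elsewhere it follows from the argument with the longitude. By Lemma~\ref{lm-neck} ii), each standard neck contributes at most $CW$ to the integral of $\rho_{\Sigma'}^{-2}$. Therefore
\be
\label{split}
\int_{\Sigma'}\rho_{\Sigma'}^{-2}\ dA\le CWE^2+C\sum_{\mathcal B}\int_{\Sigma\cap{\mathcal B}}d^{-2}\ dA\quad.
\ee

\medskip

STEP 3: {\it the bodies.} Let $x\in\Sigma$ lie outside the necks, and let $s:=d(x)$. By Lemma~\ref{lm-points} ii) there is $i$ with $R_i\ge s$ and $|x-a_i|\le2s$. We have $r_i\le4s$. This is clear if $|x-a_i|\ge r_i/2$. Otherwise all the other centres are at distance at least $r_i/2$ from $x$, and so $s\ge r_i/2$. Thus $t:=\max(|x-a_i|,r_i)$ satisfies
\[
s/2\le t\le4s\quad,\qquad r_i\le t\le4R_i\quad.
\]
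By the first inclusion in (\ref{where}), $t$ is within a factor $2^{11}$ of a radius $m$ marked for $i$. Hence $x\in\overline{B}_{2^{11}m}(a_i)$ and $d(x)\ge2^{-13}m$. By (\ref{mono}), each marked radius accounts for at most $CW$ of the last sum in (\ref{split}). There are at most $CE^2$ marked radii, and the proposition follows.\hfill$\Box$

\section{Polyhedral approximation and the proof of Theorem~\ref{th-main}.}

The next statement involves no curvature.

\begin{Prop}{\bf[Polyhedral approximation]}
\label{pr-poly}
Every surface $\Sigma$ of positive genus is isotopic to an embedded polyhedral surface with at most $C\int_\Sigma\rho_\Sigma^{-2}\,dA$ triangles.\hfill$\Box$
\end{Prop}

\noindent{\bf Proof of Proposition~\ref{pr-poly}.}

STEP 1: {\it a decomposition into convex cells.} Put $r:=\rho_\Sigma/100$. Choose a maximal set ${\mathcal P}\subset\R^3$ for which the balls $B_{r(p)}(p)$, $p\in{\mathcal P}$, are disjoint. Every $x$ is within distance $3r(x)$ of ${\mathcal P}$. Choose weights $w_p\in[0,r(p)^2]$ independently and uniformly at random, and consider the power diagram
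\[
Q_p:=\{x\ :\ |x-p|^2-w_p\le|x-q|^2-w_q\quad\forall q\in{\mathcal P}\}\quad.
\]
For $x\in Q_p$ we have $|x-p|^2\le9r(x)^2+r(p)^2$, and hence $|x-p|\le5r(p)$. So the cells $Q_p$ are compact convex polyhedra which tile $\R^3$ face to face, and
\be
\label{null}
\mbox{every loop in }\Sigma\cap Q_p\mbox{ is null-homotopic in }\Sigma\quad.
\ee
Since $r$ is $\frac1{100}$-Lipschitz, the balls $B_{5r(p)}(p)$ have bounded overlap, neighbouring cells have comparable values of $r$, and each cell has a bounded number of neighbours.

Almost surely each edge belongs to exactly three cells. By Sard's theorem, almost surely $\Sigma$ avoids the vertices and is transverse to the edges and to the faces. The edge common to $Q_p$, $Q_q$ and $Q_{q'}$ lies on the line
\[
\big(|x-q|^2-|x-p|^2\ ,\ |x-q'|^2-|x-p|^2\big)=(w_q-w_p\ ,\ w_{q'}-w_p)\quad.
\]
The left-hand side is an affine function of $x$ with gradient at most $Cr(p)$. The right-hand side has a probability density bounded by $Cr(p)^{-4}$. By the area formula, the expected number of points of $\Sigma$ on this edge is at most $Cr(p)^{-2}\Area(\Sigma\cap B_{5r(p)}(p))$. Summing over the edges, we can fix the weights so that the number $M$ of points of $\Sigma$ on all the edges satisfies
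\be
\label{weight}
M\le C\int_\Sigma\rho_\Sigma^{-2}\ dA\quad.
\ee

\medskip

STEP 2: {\it a spine.} The faces meet $\Sigma$ in a trivalent graph with $M$ vertices, together with some closed curves. Call {\it piece} a component of some $\Sigma\cap Q_p$. By (\ref{null}), each boundary curve of a piece $F$ bounds a disc in $\Sigma$. This disc is unique because $g\ge1$.

One of these discs contains $F$. Otherwise $\Sigma$ would be $F$ with discs attached, so $\pi_1(F)\to\pi_1(\Sigma)$ would be onto, against (\ref{null}). Call this disc $\Delta_F$. It is a union of pieces, and it coincides with $F$ near its boundary.

Let $F'$ be another piece. If $F'\subset\Delta_F$, then $\Delta_{F'}\subset\Delta_F$ by uniqueness, and symmetrically. If neither piece lies in the disc of the other, the interior of $\Delta_F$ misses $\p\Delta_{F'}$ and is not contained in $\Delta_{F'}$. The two discs then have disjoint interiors.

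The maximal discs $\Delta_1,\dots,\Delta_J$ of this family therefore cover $\Sigma$ and have disjoint interiors. Let $G$ be the union of their boundaries. It is connected, because $\Sigma$ is connected and each $\p\Delta_j$ is. It is not a circle, because $g\ge1$. Near a vertex of $G$ each $\Delta_j$ occupies at most one of the three sectors. So $G$ is a trivalent graph, with at most $3M/2$ arcs, each contained in a face. Each curve $\gamma_j:=\p\Delta_j$ lies on the boundary of a cell $Q(j)$ which contains a collar of $\gamma_j$ in $\Delta_j$. Curves assigned to the same cell are disjoint.

\medskip

STEP 3: {\it moving the discs into the cells.} The curves assigned to a cell lie on a sphere. They bound disjoint discs $\Delta'_j$ properly embedded in that cell, and we may take $\Delta'_j$ equal to $\Delta_j$ near $\gamma_j$. The union $\Sigma_1$ of the $\Delta_j'$ is an embedded closed surface which coincides with $\Sigma$ near $G$.

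Let $Y$ be the complement in $\Sp^3$ of a thin regular neighbourhood of $G$. Since $G$ is connected, $Y$ is irreducible by Alexander's theorem. In $Y$, the surfaces $\Sigma$ and $\Sigma_1$ are two systems of disjoint properly embedded discs with the same boundary. In an irreducible manifold two such systems are isotopic relative to the boundary. This is the usual innermost circle argument, applied to one disc after another. So $\Sigma_1$ is isotopic to $\Sigma$.

\medskip

STEP 4: {\it straightening.} In each face we replace the arcs of $G$ by polygonal arcs with the same endpoints. An arc joining two different edges is replaced by a chord. An arc returning to the same edge is replaced by two segments making a fixed small angle with that edge. The new arcs are disjoint. By the Schoenflies theorem they are the images of the old ones under a homeomorphism of the face which fixes its boundary. Let $\gamma_j^*$ be the image of $\gamma_j$, and let $n_j$ be its number of segments. Then $\sum_jn_j\le6M$.

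Given a cell $Q$, choose an interior point $o$ and a point of $\p Q$ off the curves. For each $\gamma_j^*$ assigned to $Q$, let $O_j\subset\p Q$ be the disc it bounds which misses the latter point. These discs are nested or disjoint. Choose $\lambda_j\in(0,1)$ so that $\lambda_j<\lambda_{j'}$ whenever $O_j\supsetneq O_{j'}$. Set
\[
\Delta_j^*:=\{o+\lambda(x-o):x\in\gamma_j^*,\ \lambda_j\le\lambda\le1\}\ \cup\ \{o+\lambda_j(x-o):x\in O_j\}\quad.
\]
These are disjoint polyhedral discs in $Q$. The edges of $Q$ cut $O_j$ into polygons with at most $Cn_j$ corners in all. So $\Delta_j^*$ can be triangulated with at most $Cn_j$ triangles, with no new vertex on $\gamma_j^*$. The union $\Sigma_2$ of all the $\Delta_j^*$ is an embedded polyhedral surface with at most $CM$ triangles.

Finally we extend the homeomorphism of the faces, by coning, first to maps $\Delta_j'\to\Delta_j^*$ and then to the balls into which these discs cut the cells. We obtain a compactly supported homeomorphism of $\R^3$ which takes $\Sigma_1$ to $\Sigma_2$. With (\ref{weight}) this completes the proof.\hfill$\Box$

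\medskip

\noindent{\bf Proof of Theorem~\ref{th-main}.} Apply Proposition~\ref{pr-poly} to the surface $\Sigma'$ given by Proposition~\ref{pr-short}, and recall that $E\le C(W+g)$.\hfill$\Box$

\section{Visible sheets and the proof of Theorem~\ref{th-vol}.}

To obtain a linear bound we show that neither necks nor parallel sheets contribute to the volume. Let $\Omega$ be the bounded component of $\R^3\setminus\Sigma$, let $X$ be its closure, and let $\tilde X$ be the universal cover of $X$. Put $\delta(x):=\dist(x,\Sigma)$.

\begin{Dfi}
A {\it ray} from $x\in\Omega$ is a segment $[x,z]$ of length at most $2\delta(x)$, with $z\in\Sigma$ and $[x,z)\subset\Omega$. Its {\it cost} is the $\mu$-measure of its $\delta(x)/100$-neighbourhood. It is {\it $\ep$-quiet} if its cost exceeds the infimum of the costs of the rays from $x$ by at most $\ep$. Once a lift of $x$ is chosen, the lifted ray ends on a component of $\p\tilde X$, which we call its {\it label}.\hfill$\Box$
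\end{Dfi}

\begin{Lm}{\bf[Two labels]}
\label{lm-labels}
There is a universal $\ep_2\in(0,1)$ with the following property. Let $x_0\in\Omega$ and $\delta_0:=\delta(x_0)$. Assume that
\be
\label{inactive}
\mu\big(B_{\delta_0/\ep_2}(x_0)\setminus B_{\ep_2\delta_0}(p)\big)\le\ep_2\quad\mbox{ for some }p\in\R^3\quad.
\ee
Then the $\ep_2$-quiet rays issued from a given lift of $B_{\delta_0/10}(x_0)$ have at most two labels.\hfill$\Box$
\end{Lm}

\noindent{\bf Proof of Lemma~\ref{lm-labels}.} Suppose not, and normalize $x_0=0$, $\delta_0=1$. We get surfaces $\Sigma_j$, numbers $\ep_j\to0$, points $p_j$, and for each $j$ three $\ep_j$-quiet rays with distinct labels. After passing to a subsequence, the rays converge, and $\Sigma_j$ converges locally in the Hausdorff sense to a closed set $Z$. We may also assume that one of the following holds:
\begin{itemize}
\item $\mu_j\to0$ on compact sets, in which case we put $p:=\infty$;
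\item $p_j\to p\in Z$ and $\mu_j(B_{\ep_j}(p_j))$ is bounded away from zero.
\end{itemize}
In both cases $\mu_j\to0$ on compact subsets of $\R^3\setminus\{p\}$.

\medskip

STEP 1: {\it $Z$ is a union of parallel planes.} Take a locally finite cover of $\R^3\setminus\{p\}$ by balls $B_{r/10}(a)$ with $p\notin\overline B_{6r}(a)$. For $j$ large, Lemma~\ref{lm-flat} applies to each of them, with $\eta$ tending to $0$. By a diagonal argument we may assume that, for each ball, the set of planes given by Lemma~\ref{lm-flat} ii) converges. Call {\it plaques} the intersections of the limit planes with $B_r(a)$. By the separation property the plaques are contained in $Z$. Those attached to $B_{r/10}(a)$ cover $Z\cap B_{r/10}(a)$.

Two plaques through a common point are coplanar. Otherwise, Lemma~\ref{lm-flat} in a small ball around that point would give two disjoint discs close to transverse planes. This is impossible, since each of them separates the two sides of its plane.

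Let $\Pi$ be the plane of a plaque. It follows that the points of $\Pi\setminus\{p\}$ which lie on a plaque contained in $\Pi$ form an open and closed subset of $\Pi\setminus\{p\}$. So $\Pi\subset Z$, and no two such planes cross. Moreover $p$ is not an isolated point of $Z$, because $\Sigma_j$ is connected and has diameter at least $2$. This proves Step 1.

\medskip

STEP 2: {\it where the rays end.} Let $U$ be the component of $\R^3\setminus Z$ containing $B_1(0)$. It is a slab or a half-space, and $p\notin U$. Each compact subset of $U$ lies in $\Omega_j$ for $j$ large. By the separation property, segments converging to a segment which crosses $\p U$ transversally at a point other than $p$ meet $\Sigma_j$ near that point.

Let $x\in\overline B_{1/10}(0)$ and $h:=\dist(x,\p U)$. Consider two segments from $x$ to the nearest plane of $\p U$, both at $45$ degrees to it and in opposite directions. They have length $\sqrt2\,h$, and one of them stays at distance at least $h/2$ from $p$. Hence the infimum of the costs of the rays from $x_j$ tends to zero whenever $x_j\to x$.

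The costs of our three rays therefore tend to zero, so their limits miss $p$. These limits end in $Z$ and cannot cross $\p U$, so they end on $\p U$. Two of them end on the same plane $\Pi\subset\p U$.

\medskip

STEP 3: {\it these two rays have the same label.} Let $e$ be the unit normal of $\Pi$ pointing into $U$. Given $w\in\Pi\setminus\{p\}$, choose $r$ so small that $\overline B_{6r}(w)$ misses $p$ and that its part above $\Pi$ lies in $U$. Let $B_j$ be the ball given by Lemma~\ref{lm-flat}, with $a=w$ and $\eta$ tending to $0$. Let $V_j$ be the component of $B_j\setminus\Sigma_j$ containing $w+\frac r2e$. Its closure is a topological ball contained in $X_j$, by Alexander's theorem.

Consider the discs of $\Sigma_j\cap B_j$ which meet $B_{r/10}(w)$. Any limit of their planes meets $\overline B_{r/10}(w)$ and misses $U\cap B_r(w)$. So for $j$ large each of these discs separates $w+\frac r2e$ from $w-\frac r2e$. Distinct discs adjacent to $V_j$ cut off disjoint parts of $B_j$. Hence only one of these discs is adjacent to $V_j$.

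We lift compact convex subsets of $U$ consistently with the given lift of $B_{1/10}(0)$. This selects a lift of the simply connected set $\overline V_j$, and so the adjacent disc determines a label $\ell_j(w)$.

Now take segments in $\Omega_j$, stopped at their first point on $\Sigma_j$, which converge to a segment from a point of $U$ to a point of $\Pi\cap B_{r/10}(w)$. For $j$ large their final parts lie in $V_j$, so their label is $\ell_j(w)$. Using segments orthogonal to $\Pi$, we get $\ell_j(w)=\ell_j(w')$ for $j$ large whenever the balls $B_{r/10}(w)$ and $B_{r'/10}(w')$ overlap. Since $\Pi\setminus\{p\}$ is connected, a finite chain of such balls joins the endpoints of the two limit rays. The two labels thus agree for $j$ large, a contradiction.\hfill$\Box$

\medskip

\noindent{\bf Proof of Theorem~\ref{th-vol}.} Let $\Sigma$ be a torus which bounds a solid torus with core $K$. After a M\"obius transformation we may assume that $\infty$ is inside the solid torus, so that $X$ is the exterior of $K$.

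Choose a maximal family of points $x_\alpha\in\Omega$ for which the balls of radii $\delta(x_\alpha)/200$ are disjoint. The balls $B_\alpha:=B_{\delta(x_\alpha)/50}(x_\alpha)$ cover $\Omega$. Each $B_\alpha$ meets a bounded number of the others, and their centres lie in $B_{\delta(x_\alpha)/10}(x_\alpha)$. Call $\alpha$ {\it active} if (\ref{inactive}) fails for $x_0=x_\alpha$.

\medskip

STEP 1: {\it there are at most $CE$ active indices.} Let $\alpha$ be active and write $\delta=\delta(x_\alpha)$. Cover $B_{\delta/\ep_2}(x_\alpha)$ by a bounded number of balls of radius $\ep_2\delta/100$. Since (\ref{inactive}) fails, one of them has $\mu$-measure larger than a universal constant $\ep_3\in(0,1)$. Taking its centre as $p$, we find a second such ball, whose centre is at distance at least $\frac9{10}\ep_2\delta$ from the first.

Apply Lemma~\ref{lm-points} with $\ep=\ep_3$, and use ii) with $s=\ep_2\delta/4$. We find two distinct points $a_{i'},a_i$, with $i'<i$, in $B_{2\delta/\ep_2}(x_\alpha)$, and $R_i\ge\ep_2\delta/4$. Hence
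\[
c\,R_i\le\delta(x_\alpha)\le C\,R_i\quad,\qquad|x_\alpha-a_i|\le C\,R_i\quad.
\]
For a given $i$, only boundedly many $\alpha$ satisfy these inequalities. There are at most $E/\ep_3$ indices $i$, and Step 1 follows.

\medskip

STEP 2: {\it straightening.} Identify $\Omega$ with the hyperbolic manifold $\mathbb H^3/\pi_1(X)$, where $\mathbb H^3$ is the hyperboloid in Minkowski space. The components $L$ of $\p\tilde X$ correspond to the parabolic fixed points. We represent these equivariantly by future null vectors $n_L$.

Choose an $\ep_2$-quiet ray from each $x_\alpha$. Every lift $\tilde B$ of $B_\alpha$ then has a label $L(\tilde B)$. Take a partition of unity subordinate to the $B_\alpha$, lift it to functions $\chi_{\tilde B}$, and set
\[
{\mathcal F}:=\sum_{\tilde B}\chi_{\tilde B}\ n_{L(\tilde B)}\quad.
\]
This is an equivariant map to the closed future cone. It equals $n_L$ near $L$, because $\Sigma$ has a collar.

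The projectivization of ${\mathcal F}$ descends to a map from $(X,\p X)$ to the one-point compactification $(\Omega\cup\{*\},*)$, the directions $n_L$ being sent to $*$. This map is continuous, because future vectors tending to a positive multiple of $n_L$, and exceeding a fixed such multiple by a future vector, enter every horoball at $n_L$.

Multiply the developing map by an invariant positive function so that it extends continuously by $n_L$ on each $L$. Interpolating linearly between it and ${\mathcal F}$ gives a homotopy from our map to the map which collapses $\p X$. So our map has degree one, and it is onto.

The image of $B_\alpha$ lies in the projection of the ideal polyhedron spanned by the labels of the balls which meet a lift of $B_\alpha$. If $\alpha$ is not active, there are at most two such labels by Lemma~\ref{lm-labels}, and the image has measure zero. If $\alpha$ is active, the polyhedron is covered by a bounded number of ideal tetrahedra, so its volume is at most $C$. By Step 1,
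\[
\Vol(\Sp^3\setminus K)\le CE=4C\,W(\Sigma)\quad.
\]
\hfill$\Box$

\section{Counting isotopy classes and crossings.}

\noindent{\bf Proof of Corollary~\ref{co-count}.} By Theorem~\ref{th-main} it is enough to count polyhedral surfaces with at most $n\le C\Lambda^3$ triangles. They have at most $3n$ vertices, and there are at most $(Cn)^{Cn}$ abstract triangulations. After a small perturbation no four vertices are coplanar.

The degenerate configurations of vertices form the zero set of a polynomial of degree at most $Cn^4$ in at most $9n$ variables. By Warren \cite{Wa}, the complement of the zero set of a polynomial of degree $k$ in $m$ variables has at most $6(2k)^m$ components. Along a path of non-degenerate configurations no new intersection between simplices appears, so the surface moves by an isotopy. There are thus at most $(Cn)^{Cn}$ classes.\hfill$\Box$

\medskip

\noindent{\bf Proof of Theorem~\ref{th-cr}.} {\it The lower bound.} Consider a torus of energy $W$ which bounds a solid torus with core $K$. By Theorem~\ref{th-main} it is isotopic to a polyhedral torus $T$ with $n\le CW^3$ triangles. Let $V$ be the corresponding solid torus. The map $H_1(T)\to H_1(V)$ is onto, and $H_1(T)$ is generated by simple cycles of edges. So one such cycle $\gamma$ is non-zero in $H_1(V)$. It has at most $3n$ edges, and hence $\Cr(\gamma)\le9n^2$.

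Pushed into $V$, the curve $\gamma$ lies in no ball of $V$. It is therefore either a core of $V$ or a satellite of $K$. Lackenby \cite{La2} proved that the crossing number of a satellite knot is at least $10^{-13}$ times that of its companion. In both cases $\Cr(K)\le CW^6$.

\medskip

{\it The upper bound.} By Ram\'irez Alfons\'in and Rasskin \cite{RR}, there is a cyclic chain of $n\le5\Cr(K)$ round balls with disjoint interiors, each tangent to the next, such that the polygon through their centres has type $K$. Tangencies between non-consecutive balls can be removed by arbitrarily small smooth dents.

Near a tangency between consecutive balls, the two spheres are graphs $z=h_+(y)\ge0$ and $z=h_-(y)\le0$ over the common tangent plane, with $h_\pm=O(|y|^2)$. For $s$ small, replace them over $\{|y|\le s\}$ by the catenoid $z=\pm s^3\cosh^{-1}(|y|/s^3)$. On $\{s\le|y|\le2s\}$ interpolate with a cut-off function. There the two sheets have opposite signs and bounded second derivatives. So the new surface is embedded, and the modification costs $O(s^2)$.

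We obtain tori which bound solid tori with core $K$, and whose energies are arbitrarily close to $4\pi n\le20\pi\Cr(K)$.\hfill$\Box$

\end{document}
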